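\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}[3]{\mbox{$\mathbf{#1}$: $\mathsf{#2}\,#3$}\quad}
\newcommand{\row}[1]{\par\medskip\noindent\underline{$a=#1$}.\quad}

\begin{document}
\title[Elliptic Scrolls and Calabi--Yau Threefolds]
{Unions of Elliptic Scrolls and the Geography of\\
Simply Connected Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct projective Calabi--Yau threefolds by smoothing unions of
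two threefolds, fibered over elliptic curves, which meet along an
abelian surface. We deduce that every pair $(a,b)$ with $1\le a\le b$
and $a+b\le 24$, with nine possible exceptions, is the pair
$(h^{1,1},h^{2,1})$ of a simply connected projective Calabi--Yau
threefold. There is no exception with $a\le 6$.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section*{Introduction}

Let $X$ be a Calabi--Yau threefold, that is, a smooth complex projective
threefold with trivial canonical bundle and $H^1(\cO_X)=H^2(\cO_X)=0$.
Its Hodge diamond is determined by the Picard number $a=h^{1,1}$ and the
number of moduli $b=h^{2,1}$. The sum $a+b$ is called the height of $X$.

In dimension two, C.~Ciliberto, A.~Lopez and R.~Miranda \cite{CLM}
constructed $K3$ surfaces of Picard number one, in every genus, by
smoothing the union of two scrolls which meet along an elliptic curve.
They went on to settle by this means which prime Fano threefolds exist.
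For Calabi--Yau threefolds the corresponding existence problem is open
even at the level of Hodge numbers. This paper is about two parts of it.
Which small pairs $(a,b)$ occur? Must a threefold with small Hodge numbers
have a nontrivial fundamental group?

We prove (Theorem \ref{main}) that every pair with $1\le a\le b$ and
$a+b\le24$ is realized by a \emph{simply connected} Calabi--Yau
threefold, except possibly for
\[
(7,8),\ (8,9),\ (9,10),\ (9,15),\ (10,11),\ (10,12),\ (10,14),\
(11,12),\ (11,13).
\]
This accounts for $135$ of the $144$ pairs in the range, and for all
those with $a\le6$. In particular every $b$ from $1$ to $23$ occurs with
Picard number one (Corollary \ref{prime}).

Complete intersections in products of projective spaces and hypersurfaces
in toric varieties have height at least $29$ (see \cite{Br}).
P.~Candelas, A.~Constantin and C.~Mishra \cite{CCM} tabulated the known
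threefolds of height at most $24$, and we have taken the bound $24$ from
them. Their table has many gaps, and a large part of it consists of free
quotients. Among the free quotients are the threefolds of V.~Braun
\cite{Br} with $(a,b)=(1,1)$, and those of V.~Braun, P.~Candelas and
R.~Davies \cite{BCD} with $(a,b)=(1,4)$. N.-H.~Lee has obtained simply
connected Moishezon threefolds with $(a,b)=(1,1)$; see \cite{L2}.
Our concern is the absence of gaps, more than any one pair.

The smoothing of two threefolds glued along a $K3$ surface goes back to
Y.~Kawamata and Y.~Namikawa \cite{KN} and A.~Tyurin \cite{T}; see also
\cite{L1}, \cite{HS} and \cite{BGM}. From \cite{KN} we take the device of
blowing up a sequence of curves on the double surface, and our
computation of the Picard number follows \cite{CLM} and \cite{L1}. With a
$K3$ surface of Picard number $\rho$ as double locus one has
$b\ge21-\rho$ \cite{L1}. A small $b$ thus forces a large $\rho$, and it is
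then hard to keep the union projective.

We use instead a product $E_1\times E_2$ of elliptic curves as the double
surface. It lies in a scroll of planes over each factor. Unions of two
such scrolls along an abelian surface were studied by K.~Hulek and
K.~Ranestad \cite{HR}. An abelian surface has $b_2=6$ and no negative
curves, so small Hodge numbers are within reach, and projectivity becomes
a linear condition on the curves which are blown up. Since
$\Hom(E_1,E_2)$ can be any positive binary form, there is enough freedom
to satisfy this condition with prescribed Hodge numbers.

Section \ref{scrolls} describes the double surface and the two
components, and Section \ref{smoothing} contains the smoothing theorem.
In Section \ref{examples} we give the examples and draw the conclusions.
They are listed in tables whose entries can be checked by hand. The method
gives only $a\le b$; the other half of the plane, which mirror symmetry
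predicts, is not treated here.

\section{Elliptic Scrolls Through an Abelian Surface}
\label{scrolls}

\subsection{Curves on a Product of Two Elliptic Curves}

Let $S=E_1\times E_2$, let $p_i:S\to E_i$ be the projections, and let
$F_i$ be the class of a fiber of $p_i$. Put $\Lambda=\Hom(E_1,E_2)$, with
the quadratic form $|\varphi|^2=\deg\varphi$. A line bundle $L$ on $S$
defines the homomorphism
\[
\varphi:E_1\to\Pic^0(E_2)=E_2,\qquad t\mapsto L_t\otimes L_0^{-1}.
\]
We identify the N\'eron--Severi group of $S$ with $\Z^2\oplus\Lambda$ by
writing the class of $L$ as $(x,y,\varphi)$, where $x=L\cdot F_1$ and
$y=L\cdot F_2$. Then $F_1=(0,1,0)$, $F_2=(1,0,0)$, and
\[
c(L):=\tfrac12L^2=xy-|\varphi|^2 .
\]
A smooth irreducible curve of class $\Gamma$ has genus $c(\Gamma)+1$.
The following fact is classical (compare \cite{SM}).

\begin{lemma}\label{forms}
Every positive definite integral quadratic form of rank one or two is
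isometric to $\Hom(E_1,E_2)$ for some $E_1$ and $E_2$.
\end{lemma}

\begin{proof}
Take $E_1=\C/\langle1,p\tau\rangle$ and $E_2=\C/\langle1,\tau\rangle$. A
homomorphism $\lambda\in\C$ has degree $p|\lambda|^2$. If $\tau$ is not
quadratic, then $\Lambda=\Z$, and the form is $pu^2$. If
$p\tau^2-m\tau+q=0$, then $\Lambda=\langle1,\tau\rangle$, and $u+v\tau$
has degree $pu^2+muv+qv^2$.
\end{proof}

\begin{lemma}\label{curves}
Let $\Gamma=(x,y,\varphi)$ with $x,y\ge0$. Put $c=c(\Gamma)$ and
$\mu=\min(x,y)$. Then $\Gamma$ is the class of a smooth irreducible curve
in each of the following cases:
\begin{itemize}
\item[(a)] $c=0$ and $\Gamma$ is primitive;
\item[(b)] $c>\mu\ge2$;
\item[(c)] $c=\mu\ge2$ and $\varphi\notin\mu\Lambda$;
\item[(d)] $0<c<\mu$, and for no integer $e$ with $0<e<\mu/c$ is
$e\varphi$ congruent modulo $\mu\Lambda$ to a vector of norm $e(\mu-ce)$.
\end{itemize}
\end{lemma}

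\begin{proof}
A primitive isotropic class of positive degree is the class of an
elliptic curve, which gives (a). In the other cases $\Gamma$ is ample. An
ample linear system on an abelian surface has a smooth irreducible member
unless it has degree one on some elliptic curve
\cite[\S10.1 and \S11.8]{BL}.

Suppose that $(e,e',\varepsilon)$ is such an elliptic curve, and by
symmetry that $\mu=x$. Then
\[
ee'=|\varepsilon|^2,\qquad xe'+ye-2\langle\varphi,\varepsilon\rangle=1 .
\]
If $e=0$, then $\varepsilon=0$ and $xe'=1$, which is impossible. Hence
$e\ge1$, and multiplying the second equation by $xe$ gives
\[
|x\varepsilon-e\varphi|^2=e(x-ce).
\]
The inequality $ce<x$ is impossible in cases (b) and (c), and is excluded
by hypothesis in case (d). So $ce=x$ and $\varphi=c\varepsilon$. Then
$c=xy-c^2ee'=x(y-ce')$ is divisible by $x$. Thus $c=x$ and
$\varphi\in x\Lambda$, which is excluded in all three cases.
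\end{proof}

\subsection{Scrolls of Planes and Quadric Bundles}

\begin{lemma}\label{planes}
For every $\psi\in\Lambda$ there is a $\PP^2$-bundle $Y\to E_1$ which
contains $S$, over $E_1$, as an anticanonical divisor with normal bundle
of class $(9,|\psi|^2,3\psi)$. Similarly there is a $\PP^2$-bundle over
$E_2$ in which the normal bundle has class $(|\psi|^2,9,3\psi)$.
\end{lemma}

\begin{proof}
Let $L$ have class $(3,0,\psi)$, and let $Y=\PP(p_{1*}L)$. The fibers of
$p_1$ embed as plane cubics, so $K_Y+S$ is pulled back from $E_1$. By
adjunction it is trivial on $S$, and hence it is trivial. The bundle
$p_{1*}L$ has degree $\chi(L)=c(L)$. The normal bundle therefore has class
$3L-c(L)F_1=(9,|\psi|^2,3\psi)$. For the second statement exchange the
factors.
\end{proof}

For two pairs of Hodge numbers we need one more kind of component.

\begin{lemma}\label{quadrics}
Let $\psi\in\Lambda$ have odd norm, and assume that $\psi$ is not
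congruent modulo $2\Lambda$ to a vector of norm one. Then there is a
smooth threefold $Y$ with a quadric surface fibration $Y\to E_1$, whose
singular fibers are two quadric cones, which contains $S$, over $E_1$, as
an anticanonical divisor with normal bundle of class
$(8,(|\psi|^2-1)/2,2\psi)$.
\end{lemma}

\begin{proof}
Let $L$ have class $(4,0,\psi)$. Put $V=p_{1*}L$, and let $W$ be the
kernel of $\operatorname{Sym}^2V\to p_{1*}L^2$. The fibers of $p_1$ embed
in $\PP(V)$ as elliptic quartics, and the lines in the fibers of $W$ are
the quadrics containing them. These quadrics form a ruled surface
$R\to E_1$.

The rulings of a quadric over $t$ cut out two $g^1_2$'s, $M$ and $L_t-M$.
This identifies $R_t$ with the quotient of $\Pic^2(E_2)$ by
$M\mapsto L_t-M$, and the four cones correspond to the fixed points. Choose
$M_0$ with $2M_0=L_0$, and for $t=2u$ write $M=M_0+\psi(u)+z$. We find that
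\[
R=\bigl(E_1\times(E_2/\pm1)\bigr)/E_1[2],
\]
where $\tau\in E_1[2]$ acts by $(u,z)\mapsto(u+\tau,z+\psi(\tau))$. The
cones are given by $z\in E_2[2]$.

Since its degree is odd, $\psi$ identifies $E_1[2]$ with $E_2[2]$. Any two
faithful actions of $(\Z/2)^2$ on $\PP^1$ are conjugate, so there is an
equivariant isomorphism $E_1/\pm1\to E_2/\pm1$. Let $h:E_1\to E_2/\pm1$ be
the resulting map of degree two. Its graph descends to a section of $R$.

The branch points of $h$ form one orbit, and so does the image of
$E_2[2]$. If the two orbits were equal, $h$ would lift to an isomorphism
of curves $E_1\to E_2$. By equivariance its linear part would agree with
$\psi$ on $E_1[2]$, contrary to the hypothesis. The orbits are therefore
disjoint. The graph meets the locus of cones transversally in eight
points, and the section meets it transversally in two. Hence the section
defines a family of quadrics $Y\subset\PP(V)$ whose discriminant has two
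simple zeroes, and $Y$ is smooth.

The surface $S$ is cut on each fiber by a second quadric, so it is
anticanonical, as in Lemma \ref{planes}. Let $w$ be the degree of the line
subbundle of $W$ defining $Y$. The discriminant has degree
$2\deg V-4w=2$, and $\deg V=c(L)=-|\psi|^2$. By adjunction the normal
bundle has class
\[
2L-(\deg V-w)F_1=2L+\tfrac12(|\psi|^2-1)F_1 . \qedhere
\]
\end{proof}

In both Lemmas $S$ is relatively ample, and the map $Y\to E_i$ induces
isomorphisms on the fundamental group and on the cohomology of the
structure sheaf. Moreover $H^2(Y,\mathbb Q)$ has as basis the classes of
$S$ and of a fiber. For the quadric bundle this holds because the fibers
are irreducible and the monodromy around a cone exchanges the rulings. The
topological Euler number is $0$ for the scroll and $-2$ for the quadric
bundle.

\section{Smoothing the Union to a Calabi--Yau Threefold}
\label{smoothing}

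\subsection{Admissible Systems of Curves}

Fix $\psi_1,\psi_2\in\Lambda$. Let $Y_2\to E_2$ be the scroll given by
$\psi_2$. Let $Y_1\to E_1$ be either the scroll given by $\psi_1$, in
which case we put $d=9$, or the quadric bundle given by $\psi_1$, in which
case we put $d=8$. Denote by $N_i$ the class of the normal bundle of $S$
in $Y_i$.

\begin{definition}\label{admissible}
Smooth irreducible curves $\Gamma_1,\dots,\Gamma_r$ on $S$ form an
\emph{admissible system} if
\begin{itemize}
\item[(a)] $\sum\Gamma_j$ is ample and has class $N_1+N_2$, and
\item[(b)] there are distinct rational numbers $s_j\in(0,1)$, called
weights, and rational numbers $\alpha_1,\alpha_2>0$, such that numerically
\[
N_1-\sum s_j\Gamma_j=\alpha_2F_2-\alpha_1F_1 .
\]
\end{itemize}
\end{definition}

\begin{theorem}\label{smooth}
Let $\Gamma_j=(x_j,y_j,\varphi_j)$, $1\le j\le r$, be an admissible system,
and let $\rho$ be the rank of the group generated by the $\varphi_j$. Then
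there is a simply connected projective Calabi--Yau threefold with
\[
h^{1,1}=r+1-\rho,\qquad h^{2,1}=h^{1,1}+\sum_jc(\Gamma_j)+9-d .
\]
\end{theorem}

For example, take $d=9$ and $\psi_1=\psi_2=0$. A single curve of class
$(9,9,0)$ gives the Hodge numbers $(2,83)$ of the bicubic in
$\PP^2\times\PP^2$. Nine fibers of each projection give the Hodge numbers
$(19,19)$ of the threefold of C.~Schoen \cite{S}.

The degenerate threefold is built as follows. Number the curves so that
$s_1>\dots>s_r$. Since $\sum\Gamma_j$ is ample, a common translation of
the curves makes $\cO_S(\sum\Gamma_j)$ isomorphic to the product of the
two normal bundles. Let $Z_0=Y_1$, and let $Z_j$ be the blowup of
$Z_{j-1}$ along $\Gamma_j\subset S$. At each step the strict transform of
$S$ is isomorphic to $S$, is anticanonical, and is ample relative to the
blowup. Its normal bundle gets twisted by $\cO_S(-\Gamma_j)$. Put
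\[
X_1=Z_r,\qquad X_2=Y_2,\qquad X_0=X_1\cup_SX_2 .
\]
The two normal bundles of $S$ are now dual, so $X_0$ is $d$-semistable in
the sense of \cite{F}. Its dualizing sheaf is trivial on each component,
and hence is trivial, since $S$ is connected. The restriction map
\[
H^1(\cO_{X_1})\oplus H^1(\cO_{X_2})\to H^1(\cO_S)
\]
is an isomorphism, and $H^2(\cO_{X_i})=0$. The Mayer--Vietoris sequence
gives
\begin{equation}\label{vanishing}
H^1(\cO_{X_0})=H^2(\cO_{X_0})=0 .
\end{equation}

\subsection{The Projectivity of the Union}

\begin{lemma}\label{ample}
Let $g:Z\to Z'$ be a morphism of smooth projective varieties, $S\subset Z$
a $g$-ample prime divisor, and $P$ an ample $\mathbb Q$-divisor on $Z'$. If
$t>0$ is rational and $g^*P+tS$ is ample on $S$, then it is ample on $Z$.
\end{lemma}

\begin{proof}
For small $\epsilon>0$ the divisor $g^*P+\epsilon S$ is ample. For $t'$
slightly larger than $t$, the divisor $g^*P+t'S$ is ample on $S$, and both
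of its terms are nonnegative on curves not contained in $S$; so it is nef.
The given divisor is a positive combination of these two.
\end{proof}

\begin{lemma}\label{projective}
The union $X_0$ is projective.
\end{lemma}

\begin{proof}
Put $t_0=0$ and $t_j=1-s_j$, and choose a rational $t_{r+1}\in(t_r,1)$. On
$S$ consider the classes
\[
H(t)=\alpha_1F_1+tN_1-\sum_{j=1}^r\max(t-t_j,0)\,\Gamma_j .
\]
By Definition \ref{admissible}(b),
\[
H(t)=(1-t)\alpha_1F_1+t\alpha_2F_2
+\sum_{j=1}^r\min\bigl(t(1-t_j),\,t_j(1-t)\bigr)\,\Gamma_j .
\]
Every curve on $S$ is nef, so $H(t)$ is ample for $0<t<1$.

Let $P_{-1}$ be a $\mathbb Q$-divisor of degree $\alpha_1$ on $E_1$. For
$0\le j\le r$, let $P_j$ be the sum of $(t_{j+1}-t_j)S$ and the pullback
of $P_{j-1}$ to $Z_j$. Its restriction to $S$ has class $H(t_{j+1})$. By
Lemma \ref{ample} and induction, $P_r$ is ample on $X_1$.

For $t\ge t_r$, Definition \ref{admissible} gives
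$H(t)=\alpha_2F_2+(1-t)N_2$. Lemma \ref{ample}, applied to $X_2\to E_2$,
shows that $H(t_{r+1})$ is also the restriction of an ample class on $X_2$.

Taking multiples, we have ample line bundles on $X_1$ and $X_2$ whose
restrictions to $S$ differ by an element of
$\Pic^0(S)=\Pic^0(E_1)\times\Pic^0(E_2)$. After twisting by pullbacks from
$E_1$ and $E_2$ they agree on $S$, and they glue to an ample line bundle
on $X_0$.
\end{proof}

\subsection{The Smoothing and Its Invariants}

The components of $X_0$ are irregular, so the theorem of \cite{KN} does not
apply. We use instead the logarithmic Bogomolov--Tian--Todorov theorem:
\emph{a proper, log smooth and saturated log scheme over a log point of
characteristic zero, with trivial log canonical bundle, has unobstructed
log smooth deformations.} This is the main theorem of \cite{FP}; see also
\cite{ChLM} and \cite{FFR}. In particular a proper $d$-semistable normal
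crossing variety with trivial dualizing sheaf has a semistable formal
smoothing over $\C[[t]]$.

\begin{proof}[Proof of Theorem \ref{smooth}]
Take such a formal smoothing of $X_0$. By (\ref{vanishing}) the ample
bundle of Lemma \ref{projective} extends to it, and we obtain a formal arc
in a Hilbert scheme. By Artin approximation there is a convergent arc with
the same tangent vector. It gives a projective family over a disc, with
smooth total space and local equation $uv=t$ along $S$. Let $X$ be a nearby
fiber. By (\ref{vanishing}) and semicontinuity,
$H^1(\cO_X)=H^2(\cO_X)=0$. The trivializing section of $\omega_{X_0}$
extends, because $H^1(\omega_{X_0})=0$. Thus $X$ is a projective
Calabi--Yau threefold.

Topologically $X=U_1\cup_MU_2$, where $U_i$ is the complement of an open
tubular neighborhood of $S$ in $X_i$, and $M\to S$ is the circle bundle on
the boundary \cite{C}. A fiber of the last exceptional divisor of $X_1$ is
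a $\PP^1$ which meets $S$ transversally in one point. Hence the fiber of
$M\to S$ is contractible in $U_1$. By van Kampen's theorem,
\[
\pi_1(X)=\pi_1(X_1)*_{\pi_1(S)}\pi_1(X_2)
=\pi_1(E_1)*_{\pi_1(E_1)\times\pi_1(E_2)}\pi_1(E_2)=1 .
\]

Collapsing the circles of $M$ defines a map $X\to X_0$. Its Leray sequence,
with rational coefficients, is
\[
0=H^1(X)\to H^0(S)\to H^2(X_0)\to H^2(X)\to H^1(S).
\]
We claim that the last map is zero. For each $i$ it factors, up to sign,
through the residue map $H^2(U_i)\to H^1(S)$. A class $\gamma$ in its image
is therefore killed by both Gysin maps $H^1(S)\to H^3(X_i)$. Let $H$ be an
ample class on $X_0$. By the projection formula
$\int_S\gamma\cup\eta\cup H=0$ for all $\eta$ in
$H^1(X_1)\oplus H^1(X_2)=H^1(S)$. So $\gamma=0$ by the hard Lefschetz
theorem, and $b_2(X)=b_2(X_0)-1$.

By Mayer--Vietoris, $H^2(X_0)$ is the kernel of
\[
H^2(X_1)\oplus H^2(X_2)\to H^2(S).
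\]
The source has dimension $r+4$. The image is spanned by the $F_i$, the
$N_i$ and the $\Gamma_j$. By Definition \ref{admissible} the $N_i$ are
redundant, so the image has dimension $\rho+2$. Hence
$h^{1,1}(X)=b_2(X)=r+1-\rho$.

Finally, $S$ has Euler number zero, and blowing up $\Gamma_j$ adds
$-2c(\Gamma_j)$ to the Euler number. Therefore
\[
2(h^{1,1}-h^{2,1})=\chi_{\rm top}(X_1)+\chi_{\rm top}(X_2)
=-2\sum c(\Gamma_j)-2(9-d). \qedhere
\]
\end{proof}

\section{Applications to the Geography of Calabi--Yau Threefolds}
\label{examples}

\subsection{The Main Theorem}

\begin{theorem}\label{main}
Let $1\le a\le b$ and $a+b\le24$. Suppose that $(a,b)$ is not one of
\[
(7,8),\ (8,9),\ (9,10),\ (9,15),\ (10,11),\ (10,12),\ (10,14),\
(11,12),\ (11,13).
\]
Then there is a simply connected projective Calabi--Yau threefold with
$h^{1,1}=a$ and $h^{2,1}=b$.
\end{theorem}

We will exhibit an admissible system for each pair. The next Lemma allows
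us to leave the fibers of $p_1$ and $p_2$ out of the lists.

\begin{lemma}\label{fibers}
Write $N_1+N_2=(\bar x,\bar y,\bar\varphi)$, and assume that this class is
ample. Let $(x_j,y_j,\varphi_j)$, $1\le j\le\ell$, be classes of smooth
irreducible curves, and let $s_j\in(0,1)$ be distinct rational numbers.
Assume that
\begin{itemize}
\item[(a)] the $\varphi_j$ span $\Lambda\otimes\mathbb Q$, their sum is
$\bar\varphi$, and $\sum s_j\varphi_j$ is the third coordinate of $N_1$;
\item[(b)] $\sum x_j\le\bar x$ and $\sum y_j\le\bar y$;
\item[(c)] $\sum s_jx_j<d$ and $\sum(1-s_j)y_j<9$.
\end{itemize}
Put $\kappa=\ell+\bar x+\bar y+1-\operatorname{rank}\Lambda$. Then there is
a simply connected projective Calabi--Yau threefold with Hodge numbers
\begin{equation}\label{ab}
a=\kappa-\sum(x_j+y_j),\qquad b=a+\sum(x_jy_j-|\varphi_j|^2)+9-d .
\end{equation}
\end{lemma}

\begin{proof}
Add $\bar x-\sum x_j$ fibers of class $F_2$, with distinct weights near
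$0$, and $\bar y-\sum y_j$ fibers of class $F_1$, with distinct weights
near $1$. The enlarged system has sum $N_1+N_2$ and still satisfies (c).
By (a), the equation of Definition \ref{admissible}(b) holds with
\[
\alpha_2=d-\sum s_jx_j>0,\qquad \alpha_1=9-\sum(1-s_j)y_j>0,
\]
the sums being taken over the enlarged system. Now apply Theorem
\ref{smooth}.
\end{proof}

\subsection{Patterns}

By a \emph{pattern} we mean a choice of $d$, $\Lambda$, the $\psi_i$, the
$\varphi_j$ and the $s_j$ satisfying Lemma \ref{fibers}(a). Each $\Lambda$
below is realized by Lemma \ref{forms}.

\medskip\noindent
{\bf Patterns with $\psi_1$ and $\psi_2$ independent.}
Let $\Lambda=\Z\psi_1\oplus\Z\psi_2$, with
$|u\psi_1+v\psi_2|^2=pu^2+muv+qv^2$. For the patterns $\mathsf{A_i}$ take
\[
d=9,\quad\varphi_1=4\psi_1-\psi_2,\quad\varphi_2=4\psi_2-\psi_1,\quad
(s_1,s_2)=(\tfrac45,\tfrac15).
\]
For the patterns $\mathsf{Q_i}$ take
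\[
d=8,\quad\varphi_1=3\psi_1-\psi_2,\quad\varphi_2=4\psi_2-\psi_1,\quad
(s_1,s_2)=(\tfrac8{11},\tfrac2{11}).
\]
The forms are listed in Table One. Lemma \ref{quadrics} applies to
$\mathsf{Q_1}$, which has no vector of norm one, and to $\mathsf{Q_2}$,
whose only such vectors are $\pm\psi_2$.

\begin{center}\small
\begin{tabular}{||c|c|c|c|c||}
\multicolumn{5}{c}{Table One}\\ \hline
pattern&$p,m,q$&$|\varphi_1|^2,|\varphi_2|^2$&$\bar x,\bar y$&$\kappa$\\ \hline
$\mathsf{A_1}$&$1,1,1$&$13,13$&$10,10$&$21$\\
$\mathsf{A_2}$&$1,2,2$&$10,25$&$11,10$&$22$\\
$\mathsf{A_3}$&$1,3,3$&$7,37$&$12,10$&$23$\\
$\mathsf{A_4}$&$1,3,4$&$8,53$&$13,10$&$24$\\
$\mathsf{A_5}$&$1,4,6$&$6,81$&$15,10$&$26$\\
$\mathsf{A_6}$&$1,5,7$&$3,93$&$16,10$&$27$\\
$\mathsf{A_7}$&$1,2,4$&$12,57$&$13,10$&$24$\\
$\mathsf{A_8}$&$3,6,4$&$28,43$&$13,12$&$26$\\ \hline
$\mathsf{Q_1}$&$3,4,3$&$18,35$&$11,10$&$22$\\
$\mathsf{Q_2}$&$3,1,1$&$25,15$&$9,10$&$20$\\ \hline
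\end{tabular}
\end{center}

\medskip\noindent
{\bf Patterns with $\psi_1=\psi_2=\psi$.}
Here $d=9$, $\bar x=\bar y=9+|\psi|^2$ and $\sum\varphi_j=6\psi$. We give
a relation $\sum\lambda_j\varphi_j=0$ with distinct coefficients, and take
$s_j=\frac12+\epsilon\lambda_j$ with $\epsilon>0$ small and rational. In
Table Two, $\langle n\rangle$ is $\Z$ with the form $nz^2$. The quadratic
rings carry their norm forms, $\omega$ is a primitive cube root of unity,
and $\theta$ is the square root adjoined in that row.

\begin{center}\scriptsize
\setlength{\tabcolsep}{3pt}
\begin{tabular}{||c|c|c|c|c|c|c|c||}
\multicolumn{8}{c}{Table Two}\\ \hline
&$\Lambda$&$\psi$&$\varphi_j$&$|\varphi_j|^2$&$\lambda_j$&$\bar x$&$\kappa$\\ \hline
$\mathsf{B_n}$&$\langle n\rangle$&$0$&$1,1,-2$&$n,n,4n$&$0,2,1$&$9$&$21$\\
$\mathsf{C_n}$&$\langle n\rangle$&$0$&$1,1,-1,-1$&$n,n,n,n$&$0,3,1,2$&$9$&$22$\\
$\mathsf{D}$&$\langle1\rangle$&$0$&$1,1,1,-1,-2$&$1,1,1,1,4$&$0,3,5,4,2$&$9$&$23$\\
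$\mathsf{G_n}$&$\langle n\rangle$&$1$&$3,3$&$9n,9n$&$1,-1$&$9+n$&$20+2n$\\
$\mathsf{I}$&$\langle5\rangle$&$1$&$2,2,2$&$20,20,20$&$1,0,-1$&$14$&$31$\\
$\mathsf{J}$&$\langle4\rangle$&$1$&$1,1,1,1,1,1$&$4,4,4,4,4,4$&$\pm1,\pm2,\pm3$&$13$&$32$\\ \hline
$\mathsf{K}$&$\Z[\omega]$&$0$&$1,1,\omega,\omega,\omega^2,\omega^2$&$1,1,1,1,1,1$&$\pm1,\pm2,\pm3$&$9$&$23$\\
$\mathsf{L}$&$\Z[i]$&$0$&$1{+}i,1{+}i,-1,-1,-i,-i$&$2,2,1,1,1,1$&$\pm1,\pm2,\pm3$&$9$&$23$\\
$\mathsf{R_1}$&$\Z[i]$&$0$&$1,-1{+}i,-1{-}2i,1{+}i$&$1,2,5,2$&$0,1,2,3$&$9$&$21$\\
$\mathsf{R_2}$&$\Z[\sqrt{-2}]$&$0$&$1,-1{+}\theta,-1{-}2\theta,1{+}\theta$&$1,3,9,3$&$0,1,2,3$&$9$&$21$\\
$\mathsf{T}$&$\Z[\sqrt{-2}]$&$0$&$1{+}\theta,-2{-}\theta,2{-}\theta,-1{+}\theta$&$3,6,6,3$&$0,1,3,4$&$9$&$21$\\
$\mathsf{U}$&$\Z[\sqrt{-3}]$&$1$&$2{+}\theta,1{+}\theta,3{-}2\theta$&$7,4,21$&$-5,7,1$&$10$&$22$\\
$\mathsf{V}$&$\Z[\sqrt{-3}]$&$0$&$\theta,-1{-}\theta,1{-}\theta,1{+}\theta,-1$&$3,4,4,4,1$&$-2,1,0,3,2$&$9$&$22$\\ \hline
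\end{tabular}
\end{center}

\medskip
In every pattern $N_1+N_2$ is ample. Indeed, for $d=9$ we have
\[
c(N_1+N_2)=81-18\langle\psi_1,\psi_2\rangle+|\psi_1|^2|\psi_2|^2
\ge(9-|\psi_1||\psi_2|)^2>0,
\]
and for $\mathsf{Q_1}$ and $\mathsf{Q_2}$ the values of $c(N_1+N_2)$ are
$47$ and $63$.

\subsection{The Examples}

Table Three has one paragraph for each $a$. An entry gives the value of
$b$ in boldface, then a pattern, and then the pairs $(x_j,y_j)$ in the
order of the $\varphi_j$. An exponent denotes repetition.

\medskip
\begin{center}Table Three\end{center}
{\footnotesize\raggedright
\row{1}
\e{1}{A_5}{(6,1)(9,9)}
\e{2}{Q_1}{(6,3)(5,7)}
\e{3}{A_8}{(4,7)(9,5)}
\e{4}{A_7}{(3,4)(10,6)}
\e{5}{A_4}{(2,5)(11,5)}
\e{6}{A_8}{(7,4)(6,8)}
\e{7}{A_1}{(2,8)(8,2)}
\e{8}{A_8}{(5,6)(8,6)}
\e{9}{A_3}{(7,1)(5,9)}
\e{10}{A_5}{(4,2)(11,8)}
\e{11}{A_5}{(2,3)(13,7)}
\e{12}{A_2}{(7,2)(4,8)}
\e{13}{A_6}{(1,3)(15,7)}
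\e{14}{A_2}{(2,6)(9,4)}
\e{15}{A_4}{(4,3)(9,7)}
\e{16}{A_2}{(3,6)(8,4)}
\e{17}{A_1}{(3,7)(7,3)}
\e{18}{A_2}{(6,2)(5,8)}
\e{19}{A_2}{(6,3)(5,7)}
\e{20}{A_2}{(6,4)(5,6)}
\e{21}{A_2}{(2,5)(9,5)}
\e{22}{A_2}{(5,4)(6,6)}
\e{23}{A_1}{(4,6)(6,4)}
\row{2}
\e{2}{G_5}{(5,9)(9,5)}
\e{3}{Q_2}{(5,5)(3,5)}
\e{4}{A_4}{(2,4)(11,5)}
\e{5}{A_3}{(7,1)(5,8)}
\e{6}{U}{(2,4)(2,2)(6,4)}
\e{7}{A_6}{(1,3)(14,7)}
\e{8}{G_5}{(6,8)(8,6)}
\e{9}{A_4}{(2,4)(10,6)}
\e{10}{A_3}{(6,2)(5,8)}
\e{11}{A_2}{(2,6)(8,4)}
\e{12}{A_4}{(4,2)(9,7)}
\e{13}{A_2}{(2,5)(9,4)}
\e{14}{A_2}{(6,2)(5,7)}
\e{15}{A_1}{(3,7)(6,3)}
\e{16}{A_2}{(6,4)(5,5)}
\e{17}{A_2}{(2,5)(8,5)}
\e{18}{A_1}{(3,6)(6,4)}
\e{19}{A_2}{(5,2)(6,7)}
\e{20}{A_1}{(4,5)(6,4)}
\e{21}{A_1}{(4,5)(5,5)}
\e{22}{G_2}{(4,7)(7,4)}
\row{3}
\e{3}{T}{(1,3)(3,2)(2,3)(3,1)}
\e{4}{T}{(2,2)(3,2)^2(1,3)}
\e{5}{T}{(2,2)(3,2)(2,3)(2,2)}
\e{6}{R_2}{(2,2)(1,3)(3,3)(3,1)}
\e{7}{I}{(5,4)^2(4,6)}
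\e{8}{R_2}{(2,2)^2(3,3)(2,2)}
\e{9}{R_2}{(1,1)(2,3)(3,3)(3,2)}
\e{10}{B_3}{(1,3)(5,2)(3,4)}
\e{11}{B_3}{(2,4)(3,2)(4,3)}
\e{12}{B_3}{(1,3)(4,2)(4,4)}
\e{13}{B_3}{(2,3)(3,2)(4,4)}
\e{14}{B_3}{(2,2)(3,3)(4,4)}
\e{15}{B_3}{(2,2)(2,3)(5,4)}
\e{16}{B_3}{(1,3)(3,1)(5,5)}
\e{17}{B_2}{(2,4)(3,2)(4,3)}
\e{18}{B_3}{(2,2)^2(5,5)}
\e{19}{B_2}{(2,3)(3,2)(4,4)}
\e{20}{B_2}{(2,2)(3,3)(4,4)}
\e{21}{B_2}{(2,2)(2,3)(5,4)}
\row{4}
\e{4}{I}{(4,5)^2(5,4)}
\e{5}{V}{(2,2)^4(1,1)}
\e{6}{A_2}{(6,2)(5,5)}
\e{7}{R_2}{(1,1)(2,3)(3,3)(3,1)}
\e{8}{R_2}{(1,1)(2,3)(3,3)(2,2)}
\e{9}{A_2}{(2,5)(6,5)}
\e{10}{A_2}{(4,4)(5,5)}
\e{11}{B_3}{(2,2)(3,3)(3,4)}
\e{12}{B_3}{(1,3)(3,1)(4,5)}
\e{13}{B_3}{(2,2)(3,1)(4,5)}
\e{14}{B_3}{(2,2)^2(4,5)}
\e{15}{R_1}{(1,1)(2,2)(3,4)(2,2)}
\e{16}{B_2}{(2,2)(2,4)(4,3)}
\e{17}{B_2}{(2,2)(3,3)(3,4)}
\e{18}{B_2}{(2,2)(2,3)(4,4)}
\e{19}{B_2}{(1,2)(3,3)(4,4)}
\e{20}{B_2}{(2,2)^2(4,5)}
\row{5}
\e{5}{R_2}{(1,1)(1,3)(3,3)(3,1)}
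\e{6}{R_2}{(1,1)(2,2)(3,3)(1,3)}
\e{7}{R_2}{(1,1)(2,2)(3,3)(2,2)}
\e{8}{B_3}{(1,3)(3,1)(3,5)}
\e{9}{B_3}{(1,3)(3,1)(4,4)}
\e{10}{B_3}{(2,2)(1,3)(4,4)}
\e{11}{B_3}{(2,2)^2(4,4)}
\e{12}{L}{(2,2)^3(1,1)^3}
\e{13}{B_2}{(2,1)(3,2)(2,6)}
\e{14}{K}{(2,2)^3(1,1)^3}
\e{15}{B_2}{(2,2)(2,3)(4,3)}
\e{16}{B_2}{(2,2)^2(3,5)}
\e{17}{B_2}{(2,2)^2(4,4)}
\e{18}{B_2}{(2,1)^2(3,7)}
\e{19}{B_2}{(2,2)(2,1)(4,5)}
\row{6}
\e{6}{B_3}{(1,3)(3,1)(3,4)}
\e{7}{B_3}{(2,2)(3,1)(3,4)}
\e{8}{B_3}{(2,2)^2(3,4)}
\e{9}{C_3}{(2,2)^3(1,3)}
\e{10}{C_3}{(2,2)^4}
\e{11}{J}{(2,2)^5(3,3)}
\e{12}{B_2}{(2,1)(2,2)(2,6)}
\e{13}{D}{(2,4)(1,1)^3(4,1)}
\e{14}{B_2}{(2,2)^2(3,4)}
\e{15}{B_2}{(2,2)(2,1)(3,5)}
\e{16}{B_2}{(2,2)(1,2)(4,4)}
\e{17}{B_1}{(2,2)(3,3)(1,4)}
\e{18}{B_2}{(1,2)(2,1)(4,5)}
\row{7}
\e{7}{R_1}{(1,1)(2,1)(1,5)(2,1)}
\e{9}{J}{(2,2)^5(2,3)}
\e{10}{L}{(1,2)(2,1)(2,2)(1,1)^3}
\e{11}{B_2}{(1,2)(2,1)(2,6)}
\e{12}{D}{(2,3)(1,1)^3(4,1)}
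\e{13}{C_2}{(1,2)(2,2)^3}
\e{14}{B_2}{(1,2)(2,1)(3,5)}
\e{15}{B_2}{(1,2)(2,1)(4,4)}
\e{16}{B_1}{(1,1)(2,5)(4,1)}
\e{17}{B_1}{(2,2)^2(2,4)}
\row{8}
\e{8}{J}{(2,2)^6}
\e{10}{L}{(2,2)(1,2)(1,1)^4}
\e{11}{D}{(2,2)(1,1)^3(1,4)}
\e{12}{B_2}{(1,2)(2,1)(3,4)}
\e{13}{K}{(2,3)(1,1)^5}
\e{14}{B_1}{(2,2)^2(1,4)}
\e{15}{B_1}{(1,1)(2,4)(4,1)}
\e{16}{B_1}{(1,1)(3,3)(1,4)}
\row{9}
\e{9}{L}{(1,2)(2,1)(1,1)^4}
\e{11}{C_2}{(1,2)^2(2,1)(2,2)}
\e{12}{K}{(2,2)(1,1)^5}
\e{13}{D}{(1,1)^4(2,4)}
\e{14}{B_1}{(1,1)(2,3)(1,4)}
\row{10}
\e{10}{D}{(1,1)^4(1,4)}
\e{13}{B_1}{(1,1)(2,2)(1,4)}
\row{11}
\e{11}{K}{(1,1)^6}
\row{12}
\e{12}{B_1}{(1,1)^2(1,4)}
\par}

\medskip
For instance, the entry for $(a,b)=(1,4)$ uses $\mathsf{A_7}$, with norms
$12$ and $57$ and with $\kappa=24$. It describes an elliptic curve
$(3,4,\varphi_1)$ and a curve $(10,6,\varphi_2)$ of genus four. Formula
(\ref{ab}) gives $a=24-23=1$ and $b=1+(12-12)+(60-57)=4$.

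\begin{proof}[Proof of Theorem \ref{main}]
Table Three has an entry for each pair in the statement. In each entry
Lemma \ref{fibers}(b) holds, and (\ref{ab}) gives the stated pair, by
direct addition.

Next we check Lemma \ref{fibers}(c). For the patterns of Table Two, both
sums are at most $7+O(\epsilon)$, since $\bar x\le14$. In the entries of
type $\mathsf{A_i}$ we have $x_1\le7$ and $y_2\le9$, so the sums are at most
\[
\tfrac15(3x_1+\bar x)\le\tfrac{37}5\qquad\text{and}\qquad
\tfrac15(3y_2+\bar y)\le\tfrac{39}5 .
\]
For $\mathsf{Q_1}$ they are $58/11$ and $72/11$, and for $\mathsf{Q_2}$
they are $46/11$ and $60/11$.

It remains to see that each class is represented by a smooth irreducible
curve. We use Lemma \ref{curves} and its notation. Every class in the table
has $c\ge0$. When $c=0$, either $x$ and $y$ are coprime or $\varphi$ is
primitive, so case (a) applies. When $c>0$ we always have $\mu\ge2$. When
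$c=\mu$, either $\varphi$ is primitive, or it is twice a primitive vector
and $\mu\ge3$. So cases (b) and (c) cover all classes with $c\ge\mu$.

The classes with $0<c<\mu$ are listed in Table Four, up to the order of $x$
and $y$. The last column gives all vectors of norm $e(\mu-ce)$ in
$\Lambda$, and $[u,v]$ stands for $u\psi_1+v\psi_2$.

\begin{center}\footnotesize
\begin{tabular}{||c|c|c|c|c|c|c||}
\multicolumn{7}{c}{Table Four}\\ \hline
pattern&$x,y$&$\varphi$&$c$&$e$&norm&vectors\\ \hline
$\mathsf{A_3}$&$5,8$&$[-1,4]$&$3$&$1$&$2$&none\\
$\mathsf{A_4}$&$5,11$&$[-1,4]$&$2$&$1$&$3$&none\\
&&&&$2$&$2$&$\pm[-1,1],\ \pm[-2,1]$\\
$\mathsf{A_5}$&$8,11$&$[-1,4]$&$7$&$1$&$1$&$\pm[1,0]$\\
$\mathsf{A_6}$&$7,14$&$[-1,4]$&$5$&$1$&$2$&none\\
$\mathsf{A_7}$&$6,10$&$[-1,4]$&$3$&$1$&$3$&$\pm[-1,1]$\\
$\mathsf{A_8}$&$6,8$&$[-1,4]$&$5$&$1$&$1$&$\pm[-1,1]$\\
$\mathsf{A_8}$&$5,9$&$[-1,4]$&$2$&$1$&$3$&$\pm[1,0]$\\
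&&&&$2$&$2$&none\\
$\mathsf{A_8}$&$5,6$&$[4,-1]$&$2$&$1$&$3$&$\pm[1,0]$\\
&&&&$2$&$2$&none\\ \hline
$\mathsf{G_5}$&$6,8$&$3$&$3$&$1$&$3$&none\\
$\mathsf{B_3},\mathsf{C_3}$&$2,2$&$\pm1$&$1$&$1$&$1$&none\\
$\mathsf{R_2},\mathsf{T}$&$2,2$&$\pm1+\theta$&$1$&$1$&$1$&$\pm1$\\
$\mathsf{U}$&$2,4$&$2+\theta$&$1$&$1$&$1$&$\pm1$\\
$\mathsf{U}$&$4,6$&$3-2\theta$&$3$&$1$&$1$&$\pm1$\\
$\mathsf{V}$&$2,2$&$\theta$&$1$&$1$&$1$&$\pm1$\\ \hline
\end{tabular}
\end{center}

\medskip
In no row is $e\varphi$ congruent modulo $\mu\Lambda$ to a vector of the
last column, so case (d) applies. The Theorem now follows from Lemma
\ref{fibers}.
\end{proof}

\subsection{Picard Number One and Further Questions}

A simply connected Calabi--Yau threefold has $\Pic(X)=H^2(X,\Z)$, and this
group is torsion free. The case $a=1$ of the Theorem therefore reads as
follows.

\begin{corollary}\label{prime}
For every even integer $\chi$ with $-44\le\chi\le0$ there is a simply
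connected projective Calabi--Yau threefold with $\Pic(X)\cong\Z$ and Euler
number $\chi$.
\end{corollary}

We have not found admissible systems for the nine pairs omitted from
Theorem \ref{main}. We know of no reason for these pairs to be absent, and
$(9,15)$ and $(10,14)$ do appear in the table of \cite{CCM}. Are all nine
realized by simply connected threefolds? The same question can be asked
for the pairs with $a>b$. There a different degeneration is needed, since
the Euler number of our threefolds is never positive. Finally, do the
threefolds of Theorem \ref{main} have mirrors? We do not know whether they
admit maximally unipotent degenerations, which would play the role of the
unions of planes in \cite{CLM}.

\end{document}
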